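\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title{Entropy and Lyapunov exponents of finitely valued potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-dimensional discrete Schr\"odinger operators whose potential takes finitely many values. For an ergodic potential of positive entropy, we prove that the closure of the set of energies with small Lyapunov exponent has logarithmic capacity less than one. The exponent is therefore bounded away from zero on an open interval meeting the spectrum. No mixing, local product structure or large coupling is assumed. We also show that at most $\exp(CL/\log\log L)$ potentials of period $L$ with values in a given finite set share the same spectrum. The same bound follows for positive words of a free group with a given $\SL_2$ character.
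\end{abstract}

\maketitle

\section{Introduction}

\par\textbf{Zeros of the Lyapunov exponent}
\vspace{2mm}

Fix a finite set $\A\subset\R$ with at least two elements. A sequence $V\in\A^{\mathbb Z}$ defines the operator
$$(H_V\psi)(k)=\psi(k+1)+\psi(k-1)+V(k)\psi(k)$$
on $\ell^2(\mathbb Z)$. For a word $w=v_1\dots v_k$ in the alphabet $\A$, set
$$T_v(E)=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad M_w(E)=T_{v_1}(E)\cdots T_{v_k}(E).$$
Suppose that $V$ is random, stationary and ergodic. Its Lyapunov exponent is $\gamma(E)=\lim\frac1k\mathbb E\log\|M_{V(1)\dots V(k)}(E)\|$. The spectrum $\Sigma$ of $H_V$ is almost surely constant and is the support of the density of states $dk$. The Thouless formula reads $\gamma(E)=\int\log|E-\lambda|\,dk(\lambda)$; see \cite{DF} for these facts. The logarithmic capacity of $\Sigma$ thus satisfies
\begin{equation}\label{eq_cap}
\log\capa\Sigma\ \ge\ \int\gamma\,dk\ \ge\ 0 .
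\end{equation}

A basic problem is to decide how much randomness forces $\gamma$ to be positive on the spectrum. Kotani \cite{Ko} proved that $\mathcal Z=\{\gamma=0\}$ has Lebesgue measure zero unless $V$ is periodic. This does not prevent $\mathcal Z$ from being the whole spectrum, in which case $\capa\Sigma=1$ (see \cite{Si}). The equality $\mathcal Z=\Sigma$ holds for Sturmian potentials \cite{BIST}, for subshifts satisfying Boshernitzan's condition \cite{DL} and for minimal subshifts with leading sequences \cite{GLNS}.

At the other extreme, $\mathcal Z$ is empty for independent potentials by Furstenberg's theorem \cite{Fu}. Avila, Damanik and Zhang \cite{ADZ} proved that it is finite for a non-constant, locally constant potential over a subshift of finite type with a fixed point, provided that the measure is fully supported and has a local product structure. Their proof relies on the invariance principle, which goes back to Ledrappier \cite{Le}, and on the possibility of combining the past of one sequence with the future of another. Positive entropy alone does not allow this, and it does not provide periodic orbits either. To our knowledge, it was not known whether a finitely valued potential of positive entropy can satisfy $\mathcal Z=\Sigma$.

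\vspace{3mm}
\par\textbf{Isospectral potentials and equal traces}
\vspace{2mm}

The finite volume counterpart of this question asks how many potentials $V\in\A^L$ can have the same spectrum. For unrestricted values, the number of diagonals giving prescribed eigenvalues is at most $L!$ \cite{Fr}, and this bound is attained (see also \cite{Sa}). For a fixed alphabet this is weaker than the trivial bound $|\A|^L$, and we are not aware of an earlier subexponential bound.

Coincidences do occur. The spectrum of a periodic potential only depends on $\tr M_V$, and Horowitz \cite{Ho} showed that arbitrarily many conjugacy classes of a free group can share one $\SL_2$ character. Examples among positive words are given in \cite{LLM}, and other quantitative questions on trace polynomials are studied in \cite{Ka}.

\vspace{3mm}
\par\textbf{Main results}
\vspace{2mm}

\begin{theorem}\label{thm1}
Let $V$ be a stationary ergodic $\A$-valued potential of positive entropy. There exists $\varepsilon_0>0$ such that
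$$\capa\overline{\{E\in\R:\gamma(E)\le\varepsilon_0\}}<1 .$$
In particular, $\gamma>\varepsilon_0$ on an open interval meeting $\Sigma$, one has $\int\gamma\,dk>0$, and $\capa\Sigma>1$.
\end{theorem}

The Sturmian examples show that positive entropy cannot be replaced by aperiodicity. Recall that a cocycle $A$ is \emph{uniform} if $\frac1k\log\|A_k\|$ converges uniformly to a constant \cite{Wa,GLNS}.

\begin{corollary}\label{cor1}
\begin{enumerate}
\item A subshift of $\A^{\mathbb Z}$ whose elements all have spectrum in one compact set of capacity one has zero topological entropy.
\item Every subshift of positive topological entropy carries a locally constant $\SL_2(\R)$ cocycle which is not uniform.
\end{enumerate}
\end{corollary}

For $V\in\A^L$, we also write $H_V$ for the $L\times L$ matrix with either Dirichlet or periodic boundary conditions. The choice is fixed once and for all.

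\begin{theorem}\label{thm2}
There exists $C=C(\A)$ such that, for all $L\ge16$, at most $\exp(CL/\log\log L)$ of the matrices $H_V$, $V\in\A^L$, have a given characteristic polynomial.
\end{theorem}

\begin{corollary}\label{cor2}
The same bound holds for the number of $L$-periodic $\A$-valued potentials with a given spectrum in $\ell^2(\mathbb Z)$. With $C=C(d)$, it holds for the number of positive words of length $L$ in the free group $F_d$ with a given trace function on $\operatorname{Hom}(F_d,\SL_2(\mathbb C))$.
\end{corollary}

We do not claim that these bounds are sharp. Theorem \ref{thm1} gives positivity on part of the spectrum only. Corollary \ref{cor2} does not cover words with inverse letters, because the proof of Theorem \ref{thm2} uses self-adjointness.

\vspace{3mm}
\par\textbf{Plan of the paper}
\vspace{2mm}

Both theorems follow from a compression argument. In Section \ref{sec_traces}, we attach to three words a commutator trace. It is a polynomial in $E$ whose leading coefficient is bounded below, so it cannot be small on average over a well distributed list of energies. This use of commutators is in the spirit of the height gap theorem \cite{Br,CHL}. In Section \ref{sec_planes}, we deduce that few words have a small displacement and a prescribed effect on a distant point of the hyperbolic plane. In Section \ref{sec_erasure}, we show that a fixed proportion of any word can be erased and recovered, once the position of one point is known from both ends of the word. This forces the entropy to drop. In Section \ref{sec_positivity}, such a point is supplied by small Lyapunov exponents, and in Section \ref{sec_isospectral}, by eigenfunctions. Appendix \ref{app} contains a lemma on centres of finite sets.

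\begin{notations}
The letters $C,c$ denote positive constants which only depend on $\A$ and may change from line to line. ``Large'' means larger than such a constant. We set $J=[\min\A-3,\max\A+3]$, and $\alpha$ is the least distance between two elements of $\A$. Shannon entropy, with natural logarithms, is written $\Ent$.
\end{notations}

\section{Commutator traces}\label{sec_traces}

\subsection{Separated words}

\begin{definition}
Words of the same length are \emph{separated} if, for some $j$, their prefixes of length $j$ are pairwise distinct and their suffixes starting at position $j+2$ are pairwise distinct. To three words $x_1,x_2,x_3$ we attach the polynomial
$$\tau=\tr\big[M_{x_2}M_{x_1}^{-1},\,M_{x_3}M_{x_1}^{-1}\big]-2\ \in\R[E],$$
where the bracket is the group commutator.
\end{definition}

\begin{lemma}\label{lem_lead}
For three separated words of length $k$, the polynomial $\tau$ has degree at most $6k$, and its leading coefficient has absolute value at least $\alpha^6$.
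\end{lemma}

\begin{proof}
Let $s_1,s_2,s_3$ be the polynomials $2-\tr(M_xM_{x'}^{-1})$ of the three pairs $\{x,x'\}$. Fricke's commutator identity gives
\begin{equation}\label{eq_fricke}
\tau=s_1s_2s_3+s_1^2+s_2^2+s_3^2-2(s_1s_2+s_2s_3+s_3s_1).
\end{equation}
Let $p_i\le j$ and $q_i\ge j+2$ be the first and last positions where the words of the $i$-th pair differ. After removing their common prefix and suffix, they read $vyu$ and $v'y'u'$, with letters $v\ne v'$ and $u\ne u'$. Then
$$2-s_i=\tr\left(\begin{pmatrix}1&0\\v-v'&1\end{pmatrix}M_y\begin{pmatrix}1&u'-u\\0&1\end{pmatrix}M_{y'}^{-1}\right).$$
The leading terms of $M_y$ and $M_{y'}^{-1}$ are $\operatorname{diag}(E^{|y|},0)$ and $\operatorname{diag}(0,E^{|y|})$. So $s_i$ has degree $2(q_i-p_i-1)>0$ and leading coefficient $(v-v')(u-u')$.

Since $p_3\ge\min(p_1,p_2)$ and $q_3\le\max(q_1,q_2)$, we have $p_1+p_2-p_3\le j$ and $q_1+q_2-q_3\ge j+2$. Hence $\deg s_3<\deg s_1+\deg s_2$, and similarly for the other indices. The term $s_1s_2s_3$ therefore dominates in \eqref{eq_fricke}.
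\end{proof}

\begin{lemma}\label{lem_family}
Let $m\ge3$. A subset of $\A^k$ which does not contain $m$ separated words has at most $km^2|\A|^2$ elements.
\end{lemma}

\begin{proof}
For $0\le j<k$, choose a maximal subfamily $\mathcal F_j$ which is separated at $j$. It has fewer than $m$ elements. By maximality, every word of the subset shares with an element of $\mathcal F_j$ either its prefix of length $j$ or its suffix from position $j+2$. For a given word, take the largest $j$ for which the prefix is shared; this is the case for $j=0$. If $j<k-1$, its suffix from position $j+3$ is that of an element of $\mathcal F_{j+1}$. The word is thus determined by $j$, at most two chosen elements and at most two letters.
\end{proof}

\subsection{Admissible lists}

\begin{definition}
Let $N$ be an integer and $r=N^4$. A list $\E=(E_1,\dots,E_r)\in J^r$ is \emph{admissible} if, for any three separated words of length at most $N$,
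$$\frac1r\sum_{i=1}^r\log\big(|\tau(E_i)|+e^{-N^2}\big)\ \ge\ 6\log\alpha-1 .$$
\end{definition}

\begin{lemma}\label{lem_sample}
Let $N$ be large. Let $\nu$ be a probability measure on $J$ such that $\int\log|z-E|\,d\nu(E)\ge-N^{-2}$ whenever $|\Ima z|\ge e^{-2N^2}$. Let $\Gamma\subset J$, and suppose that the points at distance more than $e^{-2N^2}$ from $\Gamma$ have $\nu$-measure at most $N^{-3}$. Then there is an admissible list with entries in $\Gamma$.
\end{lemma}

\begin{proof}
Set $\varphi=\log(|\tau|+e^{-N^2})$. Within distance one of $J$ in $\mathbb C$, we have $|\tau|,|\tau'|\le e^{CN}$. As $\tau$ is real, a root $z$ of $\tau+ie^{-N^2}$ either has distance at least one from $J$ or satisfies $|\Ima z|\ge e^{-2N^2}$. Factoring this polynomial and using Lemma \ref{lem_lead}, we get
$$\int\varphi\,d\nu\ge\int\log|\tau+ie^{-N^2}|\,d\nu\ge6\log\alpha-6/N .$$

On $J$, the function $\varphi$ is bounded by $N^2$ in absolute value and is $e^{N^2+CN}$-Lipschitz. It has at most $12N$ intervals of monotonicity, so its total variation is at most $24N^3$. Push $\nu$ to a finite subset of $\Gamma$, moving all but $N^{-3}$ of the mass by at most $3e^{-2N^2}$. Let $\E$ be the list of $r$ quantiles of the resulting measure, so that the distribution functions differ by at most $1/r$. Neither operation depends on $\tau$, and each changes the integral of $\varphi$ by $O(1/N)$.
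\end{proof}

\section{The action on a product of hyperbolic planes}\label{sec_planes}

\subsection{Walls}

Let $N$ be large and $\E$ admissible. Let $o\in\Hy$ be the fixed point of $\operatorname{SO}(2)$, so that $d(o,Mo)=2\log\|M\|$. We endow $\X=(\Hy)^r$ with the distance
$$D(p,q)=\frac1r\sum_id(p_i,q_i),$$
and also write $o$ for $(o,\dots,o)$. A word $w$ acts isometrically on $\X$ through $(M_w(E_i))_i$.

A \emph{wall} is a geodesic line in one of the factors. By Crofton's formula, the lines of $\Hy$ carry an invariant measure for which those separating two points have measure equal to their distance. Let $|\cdot|$ be the average of these measures over the $r$ factors, and $[p|q]$ the set of walls separating $p$ from $q$. Then $|[p|q]|=D(p,q)$. Up to null sets, $[p|q]$ is the symmetric difference of $[p|\theta]$ and $[q|\theta]$, for any $\theta\in\X$.

\subsection{The counting lemma}

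\begin{lemma}\label{lem_count}
There exist $\delta\in(0,1)$ and $\Lambda\ge1$, depending only on $\A$, such that the following holds for all $a,b\in\X$ and $k\le N$.
\begin{enumerate}
\item At most $Ck$ words $x\in\A^k$ satisfy $D(a,xb)\le\delta$.
\item Let $\theta\in\X$, $t\ge\delta$ and $\kappa\in(0,1]$. Let $Z$ be a set of walls, of measure at most $N^2$ in each factor, with $\kappa^3|Z|\ge\Lambda t$. Then at most $Ck/\kappa^2$ words $x\in\A^k$ satisfy
$$D(a,xb)\le t\qquad\text{and}\qquad|Z\cap[b|x^{-1}\theta]|\ge\kappa|Z| .$$
The same holds with $[a|x\theta]$ in place of $[b|x^{-1}\theta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider three separated words $x_1,x_2,x_3$ and work in the factor of an energy $E$. Write $a=go$ and $b=g'o$, and set
$$B_i=g^{-1}M_{x_i}g',\qquad G_i=B_iB_1^{-1},\qquad t_E=\sum_{i=1}^3d(a,x_ib).$$
Then $\|G_2\|,\|G_3\|\le e^{t_E/2}$. Moreover $\tau(E)=-\det(G_2G_3-G_3G_2)$ is a polynomial of degree four in the entries of $G_2,G_3$.

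(1) This polynomial vanishes on pairs of rotations, and $G_i$ is within $e^{t_E/2}-1$ of a rotation. So $|\tau(E)|\le Ct_Ee^{2t_E}$. If the three words satisfy $D(a,x_ib)\le\delta$, Jensen's inequality bounds the average of $\log(|\tau|+e^{-N^2})$ over $\E$ by $C+6\delta+\log(3\delta+e^{-N^2})$. For small $\delta$ this contradicts admissibility, and Lemma \ref{lem_family} concludes.

(2) Suppose that $m=\lceil6/\kappa\rceil$ separated words satisfy both conditions, and set $\theta_i=x_i^{-1}\theta$. A wall of $Z$ belongs on average to at least $\kappa m\ge6$ of the sets $[b|\theta_i]$. Since $\binom f3\ge(f-2)_+^3/6$, convexity provides three of the words, say $x_1,x_2,x_3$, such that
$$S=Z\cap[b|\theta_1]\cap[b|\theta_2]\cap[b|\theta_3]\quad\text{satisfies}\quad|S|\ge\tfrac8{27}\kappa^3|Z| .$$
Let $s_E\le N^2$ be the measure of $S$ in the factor of $E$, and $\rho=d(a,\theta)$. Choose $g$ so that $\theta=g\Delta o$ with $\Delta=\operatorname{diag}(e^{\rho/2},e^{-\rho/2})$. For $i=2,3$,
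$$2\log\|\Delta^{-1}G_i\Delta\|=d(\theta_i,\theta_1)\le d(b,\theta_i)+d(b,\theta_1)-2s_E\le2\rho+t_E-2s_E .$$
So the lower left entry of $G_i$ is at most $e^{t_E/2-s_E}$ in absolute value. Our polynomial vanishes on pairs of upper triangular matrices, whence $|\tau(E)|\le Ce^{2t_E-s_E}$. The average of $\log(|\tau|+e^{-N^2})$ is then at most $C+6t-\frac8{27}\Lambda t$. As $t\ge\delta$, this contradicts admissibility for large $\Lambda$, and Lemma \ref{lem_family} concludes again.

For the last assertion, apply the same argument to the matrices $M_{x_i}^{-1}$. By \eqref{eq_fricke}, they give the same $\tau$.
\end{proof}

\subsection{Centres}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem_centre}
For $R>0$ there is an $\SL_2(\R)^r$-equivariant map $\beta_R$ from finite tuples of points of $\X$ to $\X$, whose value lies in the convex hull of the tuple in each factor, with the following property. Let $k\ge2$ be a power of two, let $p_1,\dots,p_k$ have pairwise distances at most $R$, and write $\beta_I=\beta_R((p_i)_{i\in I})$. Then:
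\begin{enumerate}
\item $D(\beta_I,p_j)\le5R$ for all non-empty $I$ and all $j$;
\item there are two disjoint adjacent intervals $I',I''$ with $D(\beta_{I'},\beta_{I''})\le32R/\sqrt{\log_2k}$.
\end{enumerate}
\end{lemma}

\section{The erasure procedure}\label{sec_erasure}

\begin{notations}
Set $\Lambda_1=216\Lambda+3/\delta$ and $\Lambda_2=10(\Lambda_1+1)$. Fix a power of two $k_0$ such that $32(\Lambda_1+1)/\sqrt{\log_2k_0}\le1/(8\Lambda_2)$, and set $\ell=2k_0-1$.

Let $n$ be a large integer. Set $t_0=2n\max_{v\in\A,E\in J}\log\|T_v(E)\|$ and
$$t_{g+1}=t_g/(8\Lambda_2),\qquad R_g=(\Lambda_1+1)t_g .$$
Let $g_0$ be the first $g$ with $t_g\le\delta$. Then $2^{g_0}\le n$, and there is an integer $C_0=C_0(\A)$ such that $\ell^{g_0}\le n^{C_0-2}$. From now on $N=n^{C_0}$.

Words are cut into consecutive blocks of length $n$, called \emph{atoms}. An \emph{advice} is an element of a fixed set of cardinality $\exp(C(N/n)\log n)$.
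\end{notations}

\begin{proposition}[Erasure]\label{prop_erase}
Fix an admissible list. To each word $w\in\A^N$, set $S$ of atoms of $w$ and point $\theta\in\X$, one can associate sets of atoms $F^\pm(\theta)$ and advices $\omega^\pm(\theta)$, determining the positions of these atoms, such that:
\begin{enumerate}
\item $w$ is determined by $\theta$, $\omega^-(\theta)$ and the letters outside $F^-(\theta)$;
\item $w$ is determined by $w^{-1}\theta$, $\omega^+(\theta)$ and the letters outside $F^+(\theta)$;
\item if $D(\theta,\theta')\le1$, then $\#(S\cap F^-(\theta))+\#(S\cap F^+(\theta'))\ge c\,(\#S-N/n^2)$.
\end{enumerate}
\end{proposition}

\subsection{Islands}

Fix $w$ and $S$. Let $w_q$ be the prefix of $w$ of length $q$, and $o_q=w_qo$. We call $w_q^{-1}p$ the position of $p\in\X$ \emph{in the frame $q$}. A point is \emph{read on} the interval $(q,q']$ if it is obtained from $o_q,\dots,o_{q'}$ by iterating the maps $\beta_{R_g}$. A set $[p|p']$ is read on an interval if $p$ and $p'$ are. By equivariance, the recipe and the letters of $(q,q']$ determine such an object in every frame between $q$ and $q'$. By the convex hull property, such a set $[p|p']$ has measure at most $CN\le N^2$ in each factor.

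We construct \emph{islands} of generations $g=0,\dots,g_0$. An island of generation $g$ consists of:
\begin{itemize}
\item an interval, its \emph{span}, and a subinterval, its \emph{core}, both unions of atoms;
\item a \emph{left anchor} $a$, read on the part of the span to the left of the core;
\item a \emph{right anchor} $b$, read on the part to the right of the core, with $D(a,b)\le t_g$.
\end{itemize}
Islands of the same generation have disjoint spans. Those of generation $0$ are the atoms $(q,q+n]$ of $S$, with core equal to the span and anchors $o_q,o_{q+n}$.

For $g<g_0$, divide the islands of generation $g$ into \emph{groups} of $\ell$ consecutive ones, and discard the fewer than $\ell$ that remain. The \emph{hull} of a group is the smallest interval containing its spans. Let $a_i,b_i$ be the anchors of its $i$-th island. The group \emph{succeeds} if $D(b_i,a_j)\le\Lambda_1t_g$ for all $i<j$, and \emph{fails} otherwise.

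If the group succeeds, the $k_0$ points $a_1,a_3,\dots,a_\ell$ have pairwise distances at most $R_g$. Lemma \ref{lem_centre} provides two adjacent runs of them whose centres are at distance at most $t_{g+1}$. Say that the first run ends with $a_{2i-1}$ and the second begins with $a_{2i+1}$. We form an island of generation $g+1$ as follows. Its span is the hull, its anchors are the two centres, and its core is the whole interval between the spans of the islands $2i-1$ and $2i+1$.

We record three properties of this construction.

\smallskip
(I1) An island of generation $g$ is built from $\ell^g$ atoms of $S$, at least $\ell^{g-1}$ of which lie in its core.

\smallskip
(I2) The hull of a failed group of generation $g$ is disjoint from the other hulls of generation $g$, hence from the spans of generation $g+1$. Any hull or core of a later generation either contains it or is disjoint from it. Indeed, such an interval either lies in a span of generation $g+1$, or has its endpoints among the endpoints of these spans.

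\smallskip
(I3) Consider an island of generation $g$ with anchors $a,b$. For each $j<g$, the span of some island of generation $j$ begins where the core ends. Let $b^{(j)}$ be the left anchor of that island, and set $b^{(g)}=b$. By Lemma \ref{lem_centre}(1) and $5\sum_{i\ge j}R_i\le\Lambda_2t_j$, we have
$$D(a,b^{(j)})\le\Lambda_2t_j\qquad(0\le j\le g).$$
The mirror statement holds for $b$ and the islands whose span ends where the core begins, since both $a_1$ and $a_\ell$ are among the points to which Lemma \ref{lem_centre} was applied.

\subsection{Choosing the erased cores}

For each failed group of generation $g$, choose $i<j$ such that $Z=[b_i|a_j]$ satisfies $|Z|>\Lambda_1t_g\ge3$. The group is \emph{forward} for $\theta$ if $|Z\cap[b_i|\theta]|\ge|Z|/3$, and \emph{backward} for $\theta'$ if $|Z\cap[a_j|\theta']|\ge|Z|/3$. Almost every wall of $Z$ separates $\theta$ from exactly one of $b_i,a_j$. So if $D(\theta,\theta')\le1$, every failed group is forward for $\theta$ or backward for $\theta'$.

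Lemma \ref{lem_count}(2) allows one to erase a core in any single forward group. The groups may however be nested, and recovering one core may require knowing another. The following lemma resolves this.

\begin{lemma}\label{lem_tasks}
Suppose that the groups which are forward for $\theta$ are built from $f$ atoms in total. Then there is a set $F$ of atoms with $\#(S\cap F)\ge f/(2\ell^2)$ such that $w$ is determined by $\theta$, an advice and the letters outside $F$.
\end{lemma}

\begin{proof}
Each forward group, of generation $g$, defines a \emph{task} of generation $g$ and weight $\ell^g$. Its core $x$ and its anchor $a$ are those of the $i$-th island of the group. It also carries variable data $(b^*,Z,\kappa,t,e)$. Initially these are $b_i$, the set $Z$ above, $1/3$, $t_g$ and the right endpoint of the hull. The \emph{stretch} of the task is the interval from the right endpoint of $x$ to $e$.

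We remove tasks one step at a time, and maintain the following conditions for each remaining task.
\begin{enumerate}
\item[(a)] The point $b^*$ and the set $Z$ are read on the stretch, which lies in the hull, and
$$D(a,b^*)\le t,\quad t\ge t_g,\quad\kappa\ge2^{-g}/3,\quad(\kappa/2)^3|Z|\ge\Lambda t,\quad|Z\cap[b^*|\theta]|\ge\kappa|Z| .$$
\item[(b)] If the core of another remaining task meets the stretch and does not contain $x$, then that task has smaller generation, and its core and stretch lie in the stretch.
\end{enumerate}
They hold initially, by the choice of $\Lambda_1$ and by (I2). By (I2) again, the cores of two tasks are nested or disjoint. Call a remaining task \emph{outermost} if its core lies in no other remaining core.

\smallskip
\textbf{One step.} Choose an outermost task $T$ with $e$ minimal and, among these, with generation $g$ minimal. Let $x$ be its core. By (b), no outermost core meets its stretch. We define a reference point $p$ and an interval $U$.

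If no outermost core lies to the left of $x$, set $p=\theta$ and $U=(0,e]$. Otherwise let $T'$ be the outermost task whose core $x'$ is the nearest to the left of $x$. By minimality of $e$, the stretch of $T'$ contains $x$, so $T'$ has generation $g'>g$ by (b). Let $p$ be the point $b^{(g+1)}$ given by (I3) for the island of $T'$, and let $U$ be the interval from the right endpoint of $x'$ to $e$. By (I2), the hull of $T$ lies to the right of $x'$, and $p$ is read on the interval between $x'$ and this hull.

In both cases, $x$ is the only outermost core meeting $U$. There are now two possibilities.
\begin{itemize}
\item If $|Z\cap[b^*|p]|\ge\kappa|Z|/2$, we \emph{accept} $T$. We erase $x$, and remove $T$ together with all tasks whose core lies in $x$.
\item Otherwise $T'$ exists, and $|Z\cap[p|\theta]|\ge\kappa|Z|/2$ by (a). We \emph{reject} $T$: we remove $T$ alone, and replace the data of $T'$ by $(p,Z,\kappa/2,t/8,e)$.
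\end{itemize}
In the second case, (a) holds for $T'$, because the distance from its anchor to $p$ is at most $\Lambda_2t_{g+1}=t_g/8\le t/8$. The new stretch $U$ of $T'$ lies in the old one. Every remaining core meeting $U$ lies in $x$, and so does the corresponding hull, by (I2). These tasks have generation less than $g$. Hence (b) is preserved.

\smallskip
\textbf{Counting.} Repeat the step until no task remains, and let $F$ consist of the atoms of the accepted cores. The last observation shows that the tasks which successively pass their data to a given $T'$ have strictly decreasing generations. Their total weight is thus at most $1/(\ell-1)\le1/2$ times that of $T'$. So the tasks which are not rejected carry at least half of the total weight $f/\ell$. Their cores are erased, and distinct failed groups are built from disjoint sets of atoms. By (I1), $\#(S\cap F)\ge f/(2\ell^2)$.

\smallskip
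\textbf{Decoding.} The advice records $S$, the outcome and the chosen indices for each group, and the history of the procedure. We recover the accepted cores in order of acceptance. Consider the step at which $T$ is accepted. No core accepted later meets $U$, so the letters of $U\setminus x$ are already known. They determine $a$ and $p$ in the frame of the left endpoint of $x$, and $b^*$ and $Z$ in the frame of its right endpoint.

Since $t\ge t_g>\delta$, Lemma \ref{lem_count}(2) applies with $\kappa/2$. It leaves at most $CN4^{g_0}\le n^C$ candidates for the word $x$, and the advice records the lexicographic rank of the right one. There are at most $N/n$ groups and steps, so the advice has $O((N/n)\log n)$ bits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_erase}]
Another option is to erase the cores of the islands of generation $g_0$. Their spans are disjoint, so Lemma \ref{lem_count}(1) recovers each of them from the other letters and $O(\log n)$ bits. Let $F^-(\theta)$ be this set or the set of Lemma \ref{lem_tasks}, whichever contains more atoms of $S$.

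Let $F^+(\theta')$ be given by the mirror image of Lemma \ref{lem_tasks}. It uses the $j$-th islands of the backward groups, the mirror form of (I3) and the last assertion of Lemma \ref{lem_count}. Its decoder needs $\theta'$ in the frame $N$, that is $w^{-1}\theta'$.

At most $\ell^{g_0}\le N/n^2$ atoms of $S$ belong to discarded islands. Every other one is used in an island of generation $g_0$ or in a failed group. This gives (3).
\end{proof}

\subsection{The entropy inequality}

\begin{proposition}\label{prop_drop}
Let $P$ be a multiple of $N$. Let $W$ be a random word of length $P$ whose atoms all have the same law $\pi$, and suppose that $u:=\Ent(\pi)/n\ge1/\log n$. Suppose that, on an event of probability at least $1-1/n$, we are given a random admissible list $\E$ and random points $\theta^\pm\in\X$, taking finitely many values, such that
$$D(\theta^-,W\theta^+)\le1 .$$
Let $Y^\pm$ equal $(\E,\theta^\pm)$ on this event and a fixed symbol elsewhere. Then
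$$\Ent(W|Y^-)+\Ent(W|Y^+)\le2P(u-cu^2).$$
\end{proposition}

\begin{proof}
Let $S$ be the set of atoms $y$ of $W$ with $\pi(y)\le e^{-un/2}$, and $q$ the probability that a given atom lies in $S$. Splitting the sum which defines $\Ent(\pi)$ gives $un\le un/2+qn\log|\A|+1$. So $q\ge cu$.

Write $W=W_1\dots W_s$ with $|W_k|=N$. On the given event, apply Proposition \ref{prop_erase} to $W_k$ and the points
$$\theta_k=(W_1\dots W_{k-1})^{-1}\theta^-,\qquad\theta_k'=W_k\dots W_s\theta^+,$$
which are at distance at most one. Let $F^-$ and $F^+$ be the unions of the sets $F^-(\theta_k)$ and $F^+(\theta'_k)$ respectively. Off the event, let them be empty.

Given $Y^-$, one recovers $W$ from left to right from the advices and the atoms outside $F^-$. Given $Y^+$, one does the same from right to left with $F^+$. Hence, for each value of $Y^\pm$, the numbers $e^{-C(P/n)\log n}\prod_{y\notin F^\pm}\pi(y)$ have sum at most one over the possible words $W$. Gibbs' inequality yields
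$$\Ent(W|Y^\pm)\le Pu-\frac{un}2\,\mathbb E\,\#(S\cap F^\pm)+CP\frac{\log n}n .$$
By Proposition \ref{prop_erase}(3), the two expectations add up to at least $c(P/n)(q-2/n)$. The result follows since $u\ge1/\log n$ and $n$ is large.
\end{proof}

\section{Positivity of the Lyapunov exponent}\label{sec_positivity}

Fix a maximal $\frac12$-separated subset $\mathcal N\subset\Hy$. A ball of radius $\rho$ contains at most $Ce^\rho$ of its points.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $h>0$ be the entropy of $V$. The numbers $u=\frac1n\Ent(V(1),\dots,V(n))$ decrease to $h$. Fix a large $n$ such that $h\ge1/\log n$ and $u-cu^2<h$, where $c$ is the constant of Proposition \ref{prop_drop}. This fixes $N$ and $r$. Choose $\varepsilon_0\in(0,\log2)$ with
\begin{equation}\label{eq_eps}
u-cu^2+2r\varepsilon_0<h .
\end{equation}
The set $\Gamma=\{\gamma\le\varepsilon_0\}$ lies in $J$, since $\|M_w(E)\|\ge2^{|w|}$ for $E\notin J$.

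Suppose that $\capa\overline\Gamma\ge1$. By Frostman's theorem \cite{Ra}, the equilibrium measure $\nu$ of $\overline\Gamma$ satisfies $\int\log|z-E|\,d\nu\ge\log\capa\overline\Gamma\ge0$ for all $z\in\mathbb C$. Lemma \ref{lem_sample} provides an admissible list $\E$ in $\Gamma$.

Take $W=V(1)\dots V(P)$ and $\theta^-=o$, and let $\theta^+\in\mathcal N^r$ be a point nearest to $W^{-1}o$. Since $\sum_{p\in\mathcal N}e^{-2d(o,p)}$ is finite, we have, as $P\to\infty$,
$$\Ent(\theta^+)\le\sum_{i=1}^r\big(C+4\,\mathbb E\log\|M_W(E_i)\|\big)\le4r\varepsilon_0P+o(P).$$
Proposition \ref{prop_drop} then gives $2hP\le2\Ent(W)\le2P(u-cu^2)+4r\varepsilon_0P+o(P)$, which contradicts \eqref{eq_eps}.

So $\capa\overline\Gamma<1$. By \eqref{eq_cap}, some point of $\Sigma$ lies outside $\overline\Gamma$, and $\gamma>\varepsilon_0$ on an open interval around it. This interval has positive density of states. Therefore $\int\gamma\,dk>0$, and $\capa\Sigma>1$ by \eqref{eq_cap}.
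\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By the variational principle, a subshift of positive topological entropy carries an ergodic measure of positive entropy. Identify its alphabet with a subset of $\R$ and apply Theorem \ref{thm1}. The inequality $\capa\Sigma>1$ gives (1).

For (2), take $E\in\Sigma$ with $\gamma(E)>0$. If the Schr\"odinger cocycle at $E$ were uniform, it would grow uniformly exponentially on the subshift. By Johnson's theorem \cite{Jo,DF}, $E$ would then lie outside the spectrum of each of its elements, a contradiction.
\end{proof}

\section{Isospectral potentials}\label{sec_isospectral}

\begin{notations}
Let $n\ge\log L$ be large, and recall that $N=n^{C_0}$ and $r=N^4$. Set
$$\varepsilon=N^{-5},\quad P=\varepsilon^{-4},\quad m=\varepsilon^{-5},\quad K=\varepsilon^{-12},\quad Q=KP,\quad\eta=e^{-1/\varepsilon^2},$$
and assume that $Q^2\le L$. In the first two subsections $V\in\A^L$ is fixed, and $(\psi_j)$ is a real orthonormal eigenbasis of $H=H_V$, with eigenvalues $\lambda_j$.
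\end{notations}

\subsection{Local densities of states}

For an interval $I\subset\{2,\dots,L-1\}$, let $H_I$ be the restriction of $H$ to $I$ and $M_I$ the matrix of the word $V|_I$. Set
$$\sigma_I=\sum_j\sum_{i\in I}\psi_j(i)^2\,\delta_{\lambda_j},\qquad\Theta_I(z)=\int\log|z-\lambda|\,d\sigma_I(\lambda).$$
Both are additive in $I$, and $\sigma_I$ has mass $|I|$. The following lemma is a local form of the Thouless formula and of the Craig--Simon estimate \cite{CS}.

\begin{lemma}\label{lem_local}
Let $E\in\R$, $y>0$ and $\Delta(y)=C(1+\log^+(1/y))$. Then:
\begin{enumerate}
\item $\Theta_I(E+iy)\ge-\Delta(y)$;
\item $\log\|M_I(E)\|-\Delta(y)\le\Theta_I(E+iy)\le\log\|M_I(E+iy)\|+\Delta(y)$;
\item $\sigma_I([E-y,E+y])\le C|I|/\log(1/y)$ if $e^{-|I|}\le y\le1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the two bonds at the ends of $I$. At $E+iy$, this changes the resolvent by an operator of rank at most $4$ and norm at most $2\min(y^{-1},y^{-2})$. So the function $\Theta_I(E+iy)-\log|\det(E+iy-H_I)|$ has $y$-derivative at most $8\min(y^{-1},y^{-2})$ in absolute value. It tends to $0$ as $y\to\infty$, hence is bounded by $\Delta(y)$.

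The inverse of the determinant is, up to sign, a corner entry of the resolvent of $H_I$. So the determinant has modulus at least $y$, which gives (1). It is also the upper left entry of $M_I(E+iy)$, which gives the upper bound in (2).

The non-zero entries of $M_I(E)$ have the form $\pm\det(E-H_{I'})$, where $I'$ is obtained from $I$ by removing some of its endpoints. Their moduli do not decrease when $E$ is replaced by $E+iy$, and $\Theta_{I'}\le\Theta_I+2\Delta(y)$ at $E+iy$ by (1). This gives the lower bound in (2), after enlarging $C$.

For (3) we may assume $E\in J$. Then $\Theta_I(E+iy)\le C|I|+\sigma_I([E-y,E+y])\log(2y)$, and we compare with (1).
\end{proof}

\begin{lemma}\label{lem_record}
Let $U_1,\dots,U_K$ be continuous subharmonic functions on $\mathbb C$ with $-C\le U_k(z)\le\log(C+|z|)$, whose Laplacians are supported within distance one of $J$. For $k>m$, let $f_k$ be the positive part of the difference between $U_k$ and the $m$-th largest of $U_1,\dots,U_{k-1}$. Then $\sum_{k>m}\int f_k\,\nabla^2U_k\le Cm^2$.
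\end{lemma}

\begin{proof}
Replace $U_k$ by $\max(U_k,|z|^2-C')$ for a large constant $C'$. Nothing changes near the supports of the original Laplacians, and all the functions now agree outside a fixed disc $\mathbb D$ centred at $0$.

Let $\Phi_k$ be the sum of the $m$ largest of $U_1,\dots,U_k$. It is subharmonic, being a maximum of sums, and $f_k=\Phi_k-\Phi_{k-1}$ is supported in $\overline{\mathbb D}$. On the open set $\{f_k>0\}$, the function $\Phi_k-U_k$ is the sum of the $m-1$ largest earlier functions, so $\nabla^2U_k\le\nabla^2\Phi_k$ there. Integrating by parts,
$$\int f_k\,\nabla^2U_k\le\int f_k\,\nabla^2(\Phi_k+\Phi_{k-1})=\int_{2\mathbb D}\big(|\nabla\Phi_{k-1}|^2-|\nabla\Phi_k|^2\big).$$
The sum telescopes. Since $|\Phi_m|\le Cm$ on $3\mathbb D$, Caccioppoli's inequality gives $\int_{2\mathbb D}|\nabla\Phi_m|^2\le Cm^2$.
\end{proof}

\subsection{Balanced eigenvalues}

A \emph{window} is an interval $I=(p,p+P]$ with $Q<p<L-P-Q$. For $E\in J$, write $o_q=M_{V(1)\dots V(q)}(E)\,o\in\Hy$, and consider the unions of geodesic segments
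$$\mathcal L=\bigcup_{p-Q\le q\le p}[o_q,o_p],\qquad\mathcal R=\bigcup_{p+P\le q\le p+P+Q}[o_{p+P},o_q].$$

\begin{definition}
The energy $E$ is \emph{balanced} at $I$ if $d(\mathcal L,\mathcal R)\le\varepsilon P$. We denote by $B(I)$ the set of eigenvalues of $H$ which are not within $\sqrt\eta$ of an eigenvalue balanced at $I$.
\end{definition}

\begin{proposition}\label{prop_balanced}
Let $I_1,\dots,I_K$ be consecutive adjacent windows and $\mu_k=\sigma_{I_k}/P$. Then
$$\frac1K\sum_{k=1}^K\mu_k(B(I_k))\le C\varepsilon .$$
\end{proposition}

\begin{proof}
Choose $k$ uniformly, then $i$ uniformly in $I_k=(p,p+P]$, then $j$ with probability $\psi_j(i)^2$. Set $E=\lambda_j$. We must bound the probability that $E\in B(I_k)$. The event $\psi_j(i)^2<\varepsilon/L$ has probability at most $\varepsilon$, and we exclude it.

\smallskip
\textbf{Step 1: reduction to confined energies.} The vectors $\Psi_q=(\psi_j(q),\psi_j(q+1))$ satisfy $\Psi_{q-1}=T_{V(q)}(E)\Psi_q$. Hence $2\log(|\Psi_q|/|\Psi_p|)$ is the value at $o_q$ of the Busemann function of a point $\xi\in\partial\Hy$, normalised at $o_p$. We have $|\Psi_q|\le1$ and $|\Psi_p|\ge e^{-CP}\sqrt{\varepsilon/L}$. As $\log L\le P$, there is a constant $C_1\ge1$ such that these values, and also $d(o_p,o_{p+P})$, are at most $C_1P$.

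Call an energy \emph{left-confined} at $I_k$ if $\mathcal L$ lies within $10C_1P$ of $o_p$, and \emph{right-confined} if $\mathcal R$ lies within $10C_1P$ of $o_{p+P}$. Suppose that $E$ is neither. Then there are endpoints $o_q$ of $\mathcal L$ and $o_{q'}$ of $\mathcal R$ at distance at least $9C_1P$ from $o_p$. Their Gromov products with $\xi$, based at $o_p$, are at least $4C_1P$. By thinness of triangles, both $[o_q,o_p]$ and $[o_{p+P},o_{q'}]$ pass within a bounded distance of the point of the ray $[o_p,\xi)$ at distance $3C_1P$ from $o_p$. So $E$ is balanced.

By symmetry, it remains to bound the probability that $E$ is left-confined and lies in $B(I_k)$.

\smallskip
\textbf{Step 2: each cell is bad for few windows.} Partition $\R$ into intervals of length $\sqrt\eta$, called cells. A cell is \emph{bad} for $l$ if it contains an eigenvalue which is left-confined at $I_l$, but none which is balanced at $I_l$. We claim that a cell is bad for at most $C/\varepsilon$ indices.

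Let $l^*$ be the largest such index, and work with an eigenvalue of the cell which is left-confined at $I_{l^*}$. Let $q,q^*$ be the left endpoints of $I_1,I_{l^*}$, so that $d(o_q,o_{q^*})\le10C_1P$. Suppose that the cell is bad for $l<l^*$. Then the sets $\mathcal L,\mathcal R$ of $I_l$ are more than $\varepsilon P$ apart. Their convex hulls lie within a bounded distance of them, so the lines separating $\mathcal L$ from $\mathcal R$ have measure at least $\varepsilon P-C$. Such a line separates $o_q$ from $o_{q^*}$, and the sequence $o_q,\dots,o_{q^*}$ changes sides only within $I_l$. These sets of lines are therefore disjoint for different $l$, and the claim follows from Crofton's formula.

\smallskip
\textbf{Step 3: few cells are relevant.} Set
$$U_l(z)=\int\log\max(|z-\lambda|,\eta)\,d\mu_l(\lambda),$$
and choose $z$ uniformly on the circle of radius $\eta$ about $E$. Given $k$, the law of $z$ is $\nabla^2U_k/2\pi$. We have $U_l\ge-C$ by Lemma \ref{lem_local}(1), because $\max(|\zeta-\lambda|,\eta)\ge\frac12|\zeta\pm i\eta-\lambda|$ for all $\zeta$. By Lemma \ref{lem_record}, outside an event of probability $m/K+Cm^2/(\varepsilon K)\le C\varepsilon$, there are $m$ indices $l<k$ with
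$$U_l(z)\ge U_k(z)-\varepsilon/6 .$$
We exclude this event too.

By Lemma \ref{lem_local}(3), $\mu_l([E-\sqrt\eta,E+\sqrt\eta])\le C\varepsilon^2$. It follows that $U_l(z)=\Theta_{I_l}(E+i\eta)/P+O(\varepsilon^2)$ for all $l$. Note also that $\Delta(\eta)\le C\varepsilon^2P$.

Suppose that $E$ is left-confined and not balanced at $I_k$. Then $d(o_p,o_{p+P})>\varepsilon P$, so $U_k(z)\ge\varepsilon/3$ by Lemma \ref{lem_local}(2). The interval $I^*=I_1\cup\dots\cup I_{k-1}$ thus consists of $m$ windows with $U_l(z)\ge\varepsilon/6$ and of at most $m+1$ other intervals. Applying Lemma \ref{lem_local}(1) to the latter, we get
\begin{equation}\label{eq_high}
\Theta_{I^*}(E+i\eta)\ge m\varepsilon P/7 .
\end{equation}

On the other hand, confinement gives $\|M_I(E)\|\le e^{10C_1P}$ for every interval $I\subset I^*$. Set $\eta'=e^{-11C_1P}$. Expanding the product in powers of $\eta'$, we find $\|M_{I^*}(E+i\eta')\|\le e^{10C_1P}(1+e^{-C_1P})^Q$. By Lemma \ref{lem_local}(2),
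\begin{equation}\label{eq_low}
\Theta_{I^*}(E+i\eta')\le CP .
\end{equation}
The integrands in \eqref{eq_high} and \eqref{eq_low} differ by at most $CP$ everywhere, and by at most $\eta$ when $|\lambda-E|\ge\sqrt\eta$. Therefore
$$\sigma_{I_1\cup\dots\cup I_K}([E-\sqrt\eta,E+\sqrt\eta])\ge cm\varepsilon .$$

This measure has mass $KP$, so at most $CKP/(m\varepsilon)$ cells contain such an energy. Each of them is bad for at most $C/\varepsilon$ indices, and has $\mu_k$-measure at most $C\varepsilon^2$. If $E$ is left-confined and lies in $B(I_k)$, its cell is bad for $k$. The remaining probability is thus at most
$$\frac1K\cdot\frac{CKP}{m\varepsilon}\cdot\frac C\varepsilon\cdot C\varepsilon^2=\frac{CP}m=C\varepsilon .\qedhere$$
\end{proof}

\subsection{Counting isospectral potentials}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal C\subset\A^L$ be a set of potentials with the same characteristic polynomial. We may assume that $L$ is large and that $\log\#\mathcal C\ge L/\log\log L$.

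Choose $V\in\mathcal C$ and $p\in\{0,\dots,L-1\}$ uniformly and independently. The process $X_k=V(p+k\bmod L)$ is stationary. So $h_k=\Ent(X_1,\dots,X_k)$ is concave in $k$, and $h_L\ge\log\#\mathcal C$. In particular,
\begin{equation}\label{eq_lower}
u_k:=h_k/k\ge(\log\#\mathcal C)/L\ge1/\log\log L\qquad(k\le L).
\end{equation}

Take $n\ge\log L$ with $Q^2\le L$, and set $I=(p,p+P]$ and $W=X_1\dots X_P$. Apply Proposition \ref{prop_balanced} along each residue class of $p$ modulo $P$, and then Markov's inequality. With probability at least $1-C\varepsilon N^3-CQ/L\ge1-1/n$, the interval $I$ is a window and $\sigma_I(B(I))\le N^{-3}P$. On this event, Lemma \ref{lem_sample} applies to $\nu=\sigma_I/P$, by Lemma \ref{lem_local}(1) and since $\sqrt\eta\le e^{-2N^2}$. It provides an admissible list $\E$ of eigenvalues balanced at $I$.

For each $E_i$, choose a point of $\mathcal L$ within $\varepsilon P$ of $\mathcal R$. Let $\theta_i^-$ and $\theta_i^+$ be points of $\mathcal N$ nearest to its positions in the frames $p$ and $p+P$. Then $D(\theta^-,W\theta^+)\le1$, so Proposition \ref{prop_drop} applies.

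Each $E_i$ is one of at most $L$ numbers, \emph{which do not depend on $V$}. Given $E_i$ and the $Q$ letters following $W$, the set $\mathcal R$ is known in the frame $p+P$, and at most $CQ^2e^{\varepsilon P}$ values of $\theta_i^+$ are possible. So the conditional entropy of $Y^+$ given these letters is at most
$$r(\log L+C\log Q+\varepsilon P)\le2P/N .$$
The same holds for $Y^-$ and the $Q$ letters preceding $W$. The conditional entropy of $W$ given either set of letters is $h_{Q+P}-h_Q$. Hence
$$h_{Q+P}-h_Q\le P(u_n-cu_n^2+2/N).$$
By concavity, $u_{Q^2}\le u_n-cu_n^2+2/N+(\log|\A|)/Q$. Since $u_n\ge1/\log n$, we obtain, with a smaller constant $c$,
$$u_{Q^2}\le u_n-cu_n^2,\qquad\text{hence}\qquad1/u_{Q^2}\ge1/u_n+c .$$

We have $Q^2=n^{160C_0}$. Starting from $n=\lceil\log L\rceil$, the step $n\mapsto Q^2$ can therefore be repeated at least $c\log\log L$ times without exceeding $L$. So $u_k\le C/\log\log L$ for some $k\le L$, and \eqref{eq_lower} concludes the proof.
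\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
With periodic boundary conditions, $\det(E-H_V)=\tr M_V(E)-2$. The spectrum in $\ell^2(\mathbb Z)$ of the periodic extension of $V$ is $\{E:|\tr M_V(E)|\le2\}$. By the alternation theorem, $\tr M_V$ is the unique monic polynomial of degree $L$ with least supremum norm on this set. So the spectrum determines the characteristic polynomial, and Theorem \ref{thm2} applies.

For positive words, take $\A=\{1,\dots,d\}$ and send the $v$-th generator to $T_v(E)$. Words with the same trace function then have the same polynomial $\tr M_V$.
\end{proof}

\appendix

\section{Centres of finite sets and proof of Lemma \ref{lem_centre}}\label{app}

We define the centre in each factor separately. It is a median with an adjustable scale, in the manner of Huber's joint estimation of location and scale \cite{Hu}. Write $\langle\cdot\rangle$ for the average over $i\in I$. For $(p,s)\in\Hy\times\R$, set
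$$\rho_i(p,s)=\sqrt{R^2+s^2+d(p,p_i)^2},\qquad\Phi_I(p,s)=\langle\rho_i(p,s)\rangle-s/2 .$$
The function $\Phi_I$ is smooth, and $\Phi_I\ge\langle\rho_i\rangle/2$. So it attains its minimum $m_I>0$ at some point $(\beta_I,s_I)$.

\begin{lemma}\label{lem_convex}
For all $(p,s)$, one has $d(p,\beta_I)^2\le16\,\Phi_I(p,s)\,(\Phi_I(p,s)-m_I)$.
\end{lemma}

\begin{proof}
In the Hadamard manifold $\Hy\times\R^2$, the number $\rho_i(p,s)$ is the distance from $(p,s,0)$ to $(p_i,0,R)$. Let $\rho_i^0$ and $n_i$ be the value and the unit gradient of this distance at $(\beta_I,s_I,0)$. By minimality, $\langle n_i\rangle$ has $\Hy$-component $0$ and $s$-component $1/2$.

Let $v=(v_h,v_s,0)$ be the tangent vector at $(\beta_I,s_I,0)$ whose exponential is $(p,s,0)$, and write $\rho_i=\rho_i(p,s)$. Non-positive curvature gives
$$\rho_i^2\ge|\rho_i^0n_i+v|^2=(\rho_i^0+v\cdot n_i)^2+|v\wedge n_i|^2 .$$
Hence $\rho_i-\rho_i^0-v\cdot n_i\ge|v\wedge n_i|^2/(2\rho_i)$. We average, using $\langle v\cdot n_i\rangle=v_s/2$ and the Cauchy--Schwarz inequality:
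$$\Phi_I(p,s)-m_I\ge\frac{|v\wedge\langle n_i\rangle|^2}{2\langle\rho_i\rangle}\ge\frac{|v_h|^2/4}{4\,\Phi_I(p,s)} .\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_centre}]
By Lemma \ref{lem_convex}, $\beta_I$ is unique, hence equivariant. It lies in the convex hull of the $p_i$, because projecting onto this hull does not increase $\Phi_I$.

For every $j$, we have $\langle d(\beta_I,p_i)\rangle\le2m_I$ and $m_I\le\Phi_I(p_j,0)\le R+\langle d(p_j,p_i)\rangle$. Denote averages over the $r$ factors by a bar. Then $\overline{m_I}\le2R$, and (1) follows from the triangle inequality.

For a dyadic interval $I$ with halves $I',I''$, set $G_I=m_I-(m_{I'}+m_{I''})/2\ge0$. Since $\Phi_I=(\Phi_{I'}+\Phi_{I''})/2$, at the point $(\beta_I,s_I)$ we have $\Phi_{I'}\le2m_I$ and $\Phi_{I'}-m_{I'}\le2G_I$, and likewise for $I''$. Lemma \ref{lem_convex} gives $d(\beta_{I'},\beta_{I''})\le16\sqrt{m_IG_I}$.

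The means of $\overline{G_I}$ over the $\log_2k$ dyadic levels form a telescoping sum, which is at most $2R$. So $\overline{G_I}\le2R/\log_2k$ for some $I$. For this interval, the Cauchy--Schwarz inequality yields $D(\beta_{I'},\beta_{I''})\le32R/\sqrt{\log_2k}$.
\end{proof}

\end{document}
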